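\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fe}{\mathfrak e}
\newcommand{\e}{\varepsilon}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\jp}[1]{\langle #1\rangle}
\allowdisplaybreaks

\title[Newtonian limit for the Einstein--Boltzmann system]
{Global Solutions of the Einstein--Boltzmann System in a Periodic Box and Their Newtonian Limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

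\begin{document}
\begin{abstract}
We consider the Einstein--Boltzmann system for hard spheres on $\T^3$, without symmetry assumptions. When the cosmological constant is positive, small data generate future geodesically complete solutions, with estimates that are uniform in the speed of light $\fc\ge1$. We then prove that each regular solution of the cosmological Vlasov--Poisson--Boltzmann system with zero total momentum, whatever its size, is the limit of Einstein--Boltzmann solutions as $\fc\to\infty$. The distribution functions converge in $L^\infty_{x,p}$ at the rate $\fc^{-2}$, uniformly on the time interval of the Newtonian solution. This interval is the whole future for several classes of large data.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The Einstein--Boltzmann system}
A self-gravitating gas of colliding particles is described by a Lorentz metric $\mathbf g$ and a distribution function $f\ge0$ on its mass shell. Let $\fc\ge1$ be the speed of light and put $\e=1/\fc$. We normalize the particle mass and $4\pi G$ to one, and write the cosmological constant as $\Lambda=3\e^2H^2$ with $H\ge0$. The equations are
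\begin{equation}\label{EB}
\begin{gathered}
\mathrm{Ric}(\mathbf g)-\tfrac12R(\mathbf g)\mathbf g+\Lambda\mathbf g=2\e^4\mathbf T,\qquad
\mathbf T_{\mu\nu}=\fc\int \mathbf p_\mu\mathbf p_\nu f\,\frac{d\mathbf p}{\mathbf p^0},\\
\mathbf Xf=\e\,\mathbf p^0Q_\fc(f,f).
\end{gathered}
\end{equation}
Here $\mathbf X$ is the geodesic spray, while $\mathbf p^0$, $d\mathbf p$ and $Q_\fc$ refer to any orthonormal frame.

We need the hard sphere operator for a general value $k$ of the light speed. Put
\[
p^0=\sqrt{k^2+|p|^2},\quad \hat p=kp/p^0,\quad
\mathfrak g^2=|p-q|^2-(p^0-q^0)^2,\quad \mathfrak s=\mathfrak g^2+4k^2 .
\]
As in \cite{COWX,Groot}, $Q_k=Q_k^+-Q_k^-$ is given by
\begin{equation}\label{Qk}
\begin{gathered}
Q_k(f_1,f_2)(p)=\int_{\R^3}\int_{\mathbb S^2}B\,\big[f_1(p')f_2(q')-f_1(p)f_2(q)\big]d\sigma dq,\\
B=B(p,q)=\frac{k\,\mathfrak g\sqrt{\mathfrak s}}{4p^0q^0}\le\frac12|\hat p-\hat q|,\qquad q'=p+q-p',\\
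p'=\frac{p+q}2+\frac{\mathfrak g}2\Big(\sigma+\Big(\frac{p^0+q^0}{\sqrt{\mathfrak s}}-1\Big)\frac{(p+q)\cdot\sigma}{|p+q|^2}(p+q)\Big).
\end{gathered}
\end{equation}
Collisions conserve $p^0+q^0$, and the measure $B\,dpdqd\sigma$ is symmetric under the exchange of $(p,q)$ and $(p',q')$. The operators $p^0Q_k^\pm$ commute with Lorentz transformations. The Newtonian operator $Q$ corresponds to $B=\frac12|p-q|$ and $p'=\frac12(p+q+|p-q|\sigma)$.

We work on $[0,T)\times\T^3$, where $\T^3=\R^3/\mathbb Z^3$, with coordinates $x^0=\fc t$ and $x$. Given a reference mass $m\ge0$ with $m+H>0$, define the scale factor $a(t)$ by Friedmann's equation
\begin{equation}\label{Fried}
\cH:=\frac{a'}a=\Big(H^2a^2+\frac{2m}{3a}\Big)^{1/2},\qquad a(0)=1 .
\end{equation}
It exists on a maximal interval $[0,t_\infty)$. If $H=0$, then $t_\infty=\infty$. If $H>0$, then $t_\infty\le1/H$, but the cosmic time $\int_0^{t_\infty}a\,dt$ is infinite, so that $[0,t_\infty)$ represents \emph{the whole future}. We always take $T\le t_\infty$ finite.

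Write
\[
\mathbf g=a^2g,\qquad g=-N^2(dx^0)^2+\gamma_{ij}(dx^i+b^idx^0)(dx^j+b^jdx^0).
\]
With the symmetric matrix $E=\gamma^{-1/2}$, the vectors $e_0=N^{-1}(\partial_0-b^i\partial_i)$ and $e_I=E_I^i\partial_i$ form a $g$-orthonormal frame. We regard $f$ as a function of $(t,x,p)$, where the comoving momentum $p$ is defined by $\mathbf p=a^{-2}p^Ae_A$. Then $p^0=\sqrt{k^2+|p|^2}$, where from now on
\[
k=\fc\,a(t).
\]
The formal limit of \eqref{EB} as $\fc\to\infty$ is the cosmological Vlasov--Poisson--Boltzmann system
\begin{equation}\label{VPB}
\partial_tF+\frac pa\cdot\nabla_xF-\nabla\phi\cdot\nabla_pF=\frac1{a^3}Q(F,F),\qquad
\Delta\phi=\int F\,dp-m,
\end{equation}
in which $m$ is the total mass of $F$.

\subsection{Earlier work}
In flat spacetime, the Newtonian limit of the Boltzmann equation was proved by Calogero \cite{Calogero} for short times and by Strain \cite{Strain} near vacuum. Cao, Ouyang, Wang and Xiao \cite{COWX} constructed solutions near equilibrium on $\T^3$ with bounds uniform in $\fc$, and obtained convergence for all times at the rate $\fc^{-2+\delta}$. Their paper is the starting point of the present one. Simultaneous hydrodynamic and Newtonian limits are treated in \cite{WX,WXZ}. Gravity is absent from all these works.

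In general relativity, Rendall \cite{Rendall} established the Newtonian limit locally in time for collisionless matter, and Oliynyk \cite{Ol07} did so for perfect fluids. Liu and Oliynyk \cite{LO1,LO2} obtained global-in-time limits for fluids near a homogeneous state when $\Lambda>0$. For fixed $\fc$ and $\Lambda>0$, future stability goes back to Friedrich \cite{Friedrich} in vacuum and to Ringstr\"om \cite{Ringstrom} for collisionless matter.

Much less is known with collisions. Bancel and Choquet-Bruhat \cite{BCB} proved local existence under regularity hypotheses on the cross-section, which are discussed in \cite{LR}. Global solutions have been found in the spatially homogeneous case, see for example \cite{LN,NT}. We know of no earlier global existence theorem for \eqref{EB} without symmetry, and of no earlier proof of its Newtonian limit.

\subsection{Main results}
Fix an integer $s\ge10$ and $\beta_0>0$. Let
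\[
Z_i=\frac{p^0}k\partial_{p_i},\qquad \fe=\fc(p^0-k),\qquad
\omega=\jp p^6e^{\beta(t)\fe},\qquad \beta(t)=\beta_0\Big(1-\frac t{2T}\Big).
\]
We denote by $D^\alpha$ any product of $|\alpha|$ of the fields $\partial_{x_i}$, $Z_i$, and set
\[
\|f\|_r^2=\sum_{|\alpha|\le r}\|\omega D^\alpha f\|_{L^2_{x,p}}^2,\qquad
|F|_{r,\beta}^2=\sum_{|\alpha|\le r}\|e^{\beta|p|^2}\partial_{x,p}^\alpha F\|_{L^2_{x,p}}^2 .
\]

Initial data consist of a metric $\gamma_0$, a second fundamental form $\Pi_0$ and a function $f_0\ge0$ that satisfy the constraints
\begin{equation}\label{constr}
\begin{aligned}
R(\gamma_0)+(\operatorname{tr}\Pi_0)^2-|\Pi_0|^2&=6\e^2H^2+4\e^3\textstyle\int p^0f_0\,dp,\\
\operatorname{div}\Pi_0-d\operatorname{tr}\Pi_0&=-2\e^3\textstyle\int E^{-1}p\,f_0\,dp .
\end{aligned}
\end{equation}
A bar denotes the mean over $\T^3$. We put
\[
n=\sqrt{\det\gamma}\int f\,dp,\qquad j=\int pf\,dp,\qquad \phi_\fc=\Delta^{-1}(n-\bar n),
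\]
and measure the data by
\begin{align*}
\cN={}&\|f_0\|_s+\fc^3\big\|\gamma_0-(1-2\e^2\phi_\fc(0))I\big\|_{H^{s+1}}
+\fc^3\|\Pi_0-\e\cH(0)\gamma_0\|_{H^s}\\
&+\fc\,|\bar j(0)|+\fc^2|\bar n(0)-m| .
\end{align*}
Below, $\eta$ is the Minkowski metric.

\begin{Theorem}[Global existence]\label{T1}
Let $H>0$ and $T=t_\infty$. There are $\delta,C>0$, depending only on $H,s,\beta_0$, with the following property. For every $\fc\ge1$, data with $\cN\le\delta$ generate a solution of \eqref{EB} on $[0,t_\infty)\times\T^3$, unique in the gauge of Section \ref{S23}, with $f\ge0$ and
\begin{equation}\label{bound}
\sup_{0\le t<T}\Big\{\|f\|_s+\fc^2\|g-\eta\|_{H^{s+1}}+\fc^2\|\partial_tg\|_{H^s}\Big\}\le C\cN .
\end{equation}
This spacetime is future causally geodesically complete. As $t\to t_\infty$, $f$ converges in $L^2$, and $g$ converges in $H^s$ to a metric $-(dx^0)^2+\gamma_\infty$.
\end{Theorem}

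The next theorem involves no smallness. A solution $F\ge0$ of \eqref{VPB} with $m>0$ is called \emph{regular} on $[0,T)$ if $\sup_{t<T}|F(t)|_{s,\beta_0}<\infty$ for some $\beta_0>0$. We then use this $\beta_0$ in $\omega$.

\begin{Theorem}[Newtonian limit]\label{T2}
Let $H\ge0$, let $T\le t_\infty$ be finite, and let $F$ be a regular solution of \eqref{VPB} on $[0,T)$ with $\iint pF(0)\,dxdp=0$.

\emph{(1)} For all large $\fc$ there are data satisfying \eqref{constr} such that
\begin{equation}\label{prep}
\sup_\fc\big\{\cN+\fc^2\|f_0-F(0)\|_{s-3}\big\}<\infty .
\end{equation}

\emph{(2)} For every such family of data there are $\fc_0$ and $C$ such that, for $\fc\ge\fc_0$, the solution of \eqref{EB} exists on all of $[0,T)$ and satisfies \eqref{bound}. Moreover, after a spatial translation $x\mapsto x+X(t)$ with $|X|\le C/\fc$,
\begin{gather}
\sup_{0\le t<T}\Big\{\|f-F\|_{s-3}+\|\jp p^6(f-F)\|_{L^\infty_{x,p}}\Big\}\le\frac C{\fc^2},\label{rate}\\
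\sup_{0\le t<T}\Big\|\nabla\Big(g_{\mu\nu}+\frac{2\phi}{\fc^2a}\delta_{\mu\nu}\Big)\Big\|_{H^{s-3}}\le\frac C{\fc^3}.\label{rateg}
\end{gather}
If $T=t_\infty$, the completeness and convergence statements of Theorem \ref{T1} hold too.
\end{Theorem}

The following proposition supplies Newtonian solutions to which Theorem \ref{T2} applies.

\begin{Proposition}\label{P3}
Let $F_0\ge0$ have mass $m>0$, and let $|F_0|_{s,\beta}<\infty$ for some $\beta>0$. Then \eqref{VPB} has a regular solution with datum $F_0$ for some $T>0$. If $H>0$, one can take $T=t_\infty$ in each of the following cases.

\emph{(a)} $|F_0|_{s,\beta}\le C^{-1}He^{-C/H}$, where $C=C(s,\beta)$.

\emph{(b)} $|F_0-F_0^*|_{s,\beta}\le\delta(F_0^*,H,s,\beta)$, where $F_0^*(p)\ge0$ is any spatially homogeneous function of mass $m$ with $|F_0^*|_{s,\beta}<\infty$.
\end{Proposition}

\begin{remark}
For $\fc=1$, Theorem \ref{T1} is the future stability of the de Sitter torus as a solution of \eqref{EB}. By Proposition \ref{P3}, the Newtonian limit is global in time for data of any size if $H$ is large. For any $H>0$, it is global near every homogeneous gas, however dense and however far from thermal equilibrium.
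\end{remark}

\begin{remark}
Theorem \ref{T2} assumes nothing about the relativistic solutions after $t=0$. We do not claim that all large solutions of \eqref{VPB} stay regular. The global statements use $\Lambda>0$ in an essential way.
\end{remark}

\subsection{Key points of the proof}

$\bullet$ \emph{The Einstein equations.} We use the conformal wave gauge of Oliynyk \cite{Ol16}. As in \cite{Ol07,LO1}, we rescale the components $g^{0\nu}$ and subtract the Newtonian potential. For the unknowns $\fc^2a(g^{0\nu}-\eta^{0\nu})$ and $-\fc^2(g^{00}g^{ij}+\delta^{ij})$, the linear terms that blow up at $t_\infty$ cancel, except for a damping term. The Newtonian source of size $\fc^2$ also drops out of the equation for the second unknown. Ordinary wave energies then give bounds that are uniform in both $t$ and $\fc$.

$\bullet$ \emph{Momentum derivatives and weights.} Gravity forces us to differentiate in $p$, and differentiating \eqref{Qk} directly is delicate \cite{GS}. We commute with the boosts $Z_i$, as is done for collisionless matter in \cite{FJS}; Lorentz invariance provides a Leibniz rule for them. Uniformly in $\fc$, the operator $Q_k$ loses one factor $\jp{\hat p}$. The exponent $\fe$ in our weight is a collision invariant, and the expansion makes it decrease at the rate $|\hat p|^2$, which compensates this loss. The decrease of $\beta(t)$, a classical device \cite{UA}, absorbs the action of the force on the weight.

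$\bullet$ \emph{The rate $\fc^{-2}$.} The force differs from the Newtonian one by waves of size $\fc^{-1}$. By the wave equation, this difference is the time derivative of a term of size $\fc^{-2}$, up to an error of that size. We remove it with a corrector, in the spirit of \cite{Schochet}.

\subsection{Organization of the paper}
Section 2 contains the collision estimates, the reduced equations and the local theory. Section 3 gives the uniform estimates and proves Theorem \ref{T1}. Theorem \ref{T2} is proved in Section 4, and Proposition \ref{P3} in Section 5.

\subsection{Notations}
We write $\nabla=\nabla_x$, $\partial=(\e\partial_t,\nabla)$, $H^r=H^r(\T^3)$ and $\jp p=(1+|p|^2)^{1/2}$. The norm $\|\cdot\|_{r,*}$ is $\|\cdot\|_r$ with $\omega$ replaced by $\omega/\jp{\hat p}$. On $[0,T)$, the ratio $\cH/a$ lies between two positive constants. In Sections 2 and 3, constants in $\lesssim$ depend only on these, on $s,\beta_0$ and on an upper bound for $T$, unless stated otherwise. Put $L=1+\e\log a\le a$. Since $dt\simeq a^{-2}da$,
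\begin{equation}\label{int}
\int_0^TL^2dt\lesssim1,\qquad \e\int_0^ta\,dt'\lesssim L(t).
\end{equation}

\section{Preliminaries}

\subsection{Boosts and the collision operator}
Let $\mathcal S^l$ be the class of functions $\theta(t,p)$ with $|Z^\alpha\theta|\lesssim_\alpha\jp{\hat p}^l$ for all $\alpha$, uniformly in $\fc$ and $t$. One computes
\begin{equation}\label{alg}
\begin{gathered}
Z_i\hat p_l=\delta_{il}-k^{-2}\hat p_i\hat p_l,\qquad
[Z_i,Z_l]=k^{-2}(\hat p_iZ_l-\hat p_lZ_i),\\
[Z_i,\partial_t]=\cH k^{-2}|\hat p|^2Z_i,\qquad \operatorname{div}_pZ_i=k^{-2}\hat p_i .
\end{gathered}
\end{equation}
Since $|\hat p|\le k$ and $\cH\lesssim k$, we have $\hat p/k\in\mathcal S^0$, while $\hat p$ and $\cH k^{-2}|\hat p|^2$ belong to $\mathcal S^1$. The weight satisfies
\begin{equation}\label{wt}
\fe\ge\frac{|p||\hat p|}{2a},\qquad
-\partial_t\fe=\frac\cH a\,\frac{k^2(p^0-k)}{p^0}\ge\frac\cH{2a}|\hat p|^2,\qquad
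|Z\log\omega|\lesssim1+\frac{|p|}a .
\end{equation}
Also $\jp{p/\sqrt a}-1\le\fe\le|p|^2/2$. Because of the factor $\jp p^6$, moments of $f$ of order at most four are bounded in $H^r$ by $C\|f\|_r$.

\begin{Lemma}\label{LQ}
For $r\in\{s-3,s\}$ and any function $\psi(x)$,
\begin{equation}\label{tame}
\|\psi a^{-3}Q_k^\pm(f_1,f_2)\|_{r,*}\lesssim\|\psi\|_{H^s}\big(\|f_1\|_r\|f_2\|_{s-3}+\|f_1\|_{s-3}\|f_2\|_r\big).
\end{equation}
\end{Lemma}
\begin{proof}
The field $Z_i$ generates a boost of the mass shell. Differentiating the Lorentz invariance of $p^0Q_k^\pm$ gives
\begin{equation}\label{leib}
Z_iQ_k^\pm(f_1,f_2)=Q_k^\pm(Z_if_1,f_2)+Q_k^\pm(f_1,Z_if_2)-k^{-2}\hat p_iQ_k^\pm(f_1,f_2).
\end{equation}
We claim that
\begin{equation}\label{L2}
\|\jp{\hat p}^{-1}\omega Q_k^\pm(f_1,f_2)\|_{L^2_p}\lesssim a^{5/4}\|\omega f_1\|_{L^2_p}\|\omega f_2\|_{L^2_p}.
\end{equation}
For $Q_k^-$ this follows from $B\lesssim\jp{\hat p}\jp q$. For $Q_k^+$, note that $p^0-k$ is a convex function of $|p|$ vanishing at zero. Conservation of energy therefore implies $|p'|,|q'|\le|p|+|q|$ and $|p|\le|p'|+|q'|$. As $|\hat p|$ is increasing and concave in $|p|$, we obtain
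\[
B':=B(p',q')\le|\hat p|+|\hat q|,\qquad
\omega(p)\lesssim e^{-\beta\fe(q)}\omega(p')\omega(q').
\]
By the Cauchy--Schwarz inequality,
\[
|\omega Q_k^+|^2\lesssim\Big(\int BB'e^{-2\beta\fe(q)}dq\Big)
\Big(\iint\frac B{B'}|\omega f_1|^2(p')\,|\omega f_2|^2(q')\,d\sigma dq\Big).
\]
The first factor is $\lesssim a^{5/2}\jp{\hat p}^2$. By the symmetry of the collision measure, the $p$-integral of the second one equals $4\pi\|\omega f_1\|^2_{L^2_p}\|\omega f_2\|^2_{L^2_p}$. This proves \eqref{L2}.

By \eqref{leib}, $D^\alpha(\psi Q_k^\pm(f_1,f_2))$ is a sum of terms
\[
\theta\,\nabla^{\alpha_0}\psi\,Q_k^\pm(D^{\alpha_1}f_1,D^{\alpha_2}f_2),\qquad
\theta\in\mathcal S^0,\quad |\alpha_0|+|\alpha_1|+|\alpha_2|\le|\alpha| .
\]
Apply \eqref{L2}, placing the factor of highest order in $L^2_x$ and the other two in $L^\infty_x$. The latter have order at most $s/2$, and $s/2+2\le s-3$.
\end{proof}

\begin{Lemma}\label{LD}
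We have $\|Q_k(F,F)-Q(F,F)\|_{s-3}\lesssim k^{-2}|F|_{s,\beta_0}^2$.
\end{Lemma}
\begin{proof}
Suppose first that $|f_i|+|\nabla_pf_i|\le e^{-3\beta_0|p|^2/4}$. We show that
\begin{equation}\label{ptw}
\omega|Q_k(f_1,f_2)|+k^2\omega|(Q_k-Q)(f_1,f_2)|\lesssim e^{-\beta_0|p|/4}.
\end{equation}
Since $|p^0-q^0|\le|p-q||p+q|/(2k)$ and $(p^0+q^0)^2=\mathfrak s+|p+q|^2$,
\[0\le|p-q|-\mathfrak g\le\frac{|p-q||p+q|^2}{4k^2},\qquad
0\le\frac{p^0+q^0}{\sqrt{\mathfrak s}}-1\le\frac{|p+q|^2}{8k^2}.
\]
Hence, for $|p|+|q|\le\sqrt k$, the quantities $B,p',q'$ differ from their Newtonian values by $O(k^{-2}(|p|+|q|)^3)$, which is bounded. By the mean value theorem, the two integrands differ by $O(k^{-2}e^{-2\beta_0(|p|^2+|q|^2)/3})$.

For $|p|+|q|\ge\sqrt k$ we bound the two integrands separately. The relativistic kinetic energy $a\fe$ lies between $|p|-1$ and $|p|^2/2$. By conservation of energy, each product $f_1f_2$ is therefore at most $e^{-3\beta_0a(\fe(p)+\fe(q))/2}$. Moreover $\omega\le\jp p^6e^{\beta_0a\fe}$ and $k^2\le(|p|+|q|)^4$. Together with the first region, this proves \eqref{ptw}.

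Now $D^\alpha-\partial^\alpha_{x,p}$ is $k^{-2}$ times a differential operator of order at most $|\alpha|$ whose coefficients, and their derivatives, grow polynomially. Use \eqref{leib} for $Q_k$ and the usual Leibniz rule for $Q$. Up to terms carrying a factor $k^{-2}$, the function $D^\alpha(Q_k-Q)(F,F)$ is a sum of terms $(Q_k-Q)(\partial^{\alpha_1}F,\partial^{\alpha_2}F)$ with $|\alpha_1|+|\alpha_2|\le s-3$. All terms are covered by \eqref{ptw} and the embedding $H^3(\R^3)\subset C^1$, with the factor of lower order placed in $L^\infty_x$.
\end{proof}

\subsection{The Boltzmann equation in comoving variables}
In the canonical variables $x$ and $\xi=E^{-1}p$, the geodesic flow has the Hamiltonian $\fc(Np^0-b\cdot\xi)$. With $v=\fc p/p^0=\hat p/a$, this gives
\begin{equation}\label{char}
\dot x=NEv-\fc b,\qquad \dot p=-\fc p^0E\nabla N+Y_1p+Y_2(v,p).
\end{equation}
The matrix $Y_1$ is linear in $(\partial_tE,\ \fc b\cdot\nabla E,\ \fc\nabla b)$, and the bilinear map $Y_2$ is linear in $\nabla E$. Their coefficients are smooth functions of $g$.

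Rescaling the momentum by $a$ turns $Q_\fc$ into $a^{-4}Q_k$, and $\mathbf Xx^0=p^0/(a^2N)$. Thus the last equation in \eqref{EB} becomes
\begin{equation}\label{Boltz}
\cT f=Na^{-3}Q_k(f,f),
\end{equation}
where
\[
\cT=\partial_t+(NEv-\fc b)\cdot\nabla+\big(-\fc^2aE\nabla N+Y_1\hat p+Y_2(v,\hat p)\big)\cdot Z .
\]
Since $d\xi=\sqrt{\det\gamma}\,dp$ and collisions conserve mass,
\begin{equation}\label{cont}
\partial_tn+\operatorname{div}J=0,\qquad J=\sqrt{\det\gamma}\int(NEv-\fc b)f\,dp .
\end{equation}

\subsection{The reduced Einstein equations}\label{S23}
We raise indices with $g$. Put $u^{\mu\nu}=g^{\mu\nu}-\eta^{\mu\nu}$, so that $N^{-2}=1-u^{00}$ and $b^i=N^2u^{0i}$. The symbol $\cQ$ denotes any quadratic form in $\partial u$ whose coefficients are smooth functions of $u$ alone. Let $\Gamma^\mu=g^{\alpha\beta}\Gamma^\mu_{\alpha\beta}$ and $\ell=\log a$. Then
\begin{align*}
\mathrm{Ric}(\mathbf g)&=\mathrm{Ric}(g)-2\operatorname{Hess}\ell+2\,d\ell\otimes d\ell-(\Box_g\ell+2|d\ell|_g^2)g,\\
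\mathrm{Ric}(g)^{\mu\nu}&=\tfrac12g^{\alpha\beta}\partial_\alpha\partial_\beta u^{\mu\nu}
+\tfrac12(g^{\mu\lambda}\partial_\lambda\Gamma^\nu+g^{\nu\lambda}\partial_\lambda\Gamma^\mu)+\cQ,\\
(\operatorname{Hess}\ell)^{\mu\nu}&=\e^2\cH'g^{0\mu}g^{0\nu}
-\tfrac12\e\cH\big(g^{0\lambda}\partial_\lambda u^{\mu\nu}-g^{\mu\lambda}\partial_\lambda u^{0\nu}-g^{\nu\lambda}\partial_\lambda u^{0\mu}\big),\\
\Box_g\ell&=\e^2\cH'g^{00}-\e\cH\Gamma^0 .
\end{align*}
We impose the gauge condition
\begin{equation}\label{gauge}
\Gamma^\mu=2\e\cH u^{0\mu},
\end{equation}
which cancels the terms $g^{\mu\lambda}\partial_\lambda u^{0\nu}$. By \eqref{Fried},
\[
\cH^2-\cH'=\cH'+2\cH^2-3H^2a^2=m/a .
\]
With $\mathcal W=g^{\alpha\beta}\partial_\alpha\partial_\beta+2\e\cH g^{0\lambda}\partial_\lambda$, the Einstein equations therefore reduce to
\begin{equation}\label{red}
\mathcal Wu^{\mu\nu}+2\e^2\cH'\big(g^{0\mu}u^{0\nu}+g^{0\nu}u^{0\mu}-g^{\mu\nu}u^{00}\big)=\frac{2\e^2}a\Sigma^{\mu\nu}+\cQ,
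\end{equation}
where
\begin{equation}\label{Sigma}
\Sigma^{\mu\nu}=e_A^\mu e_B^\nu\int\frac{2p^Ap^B+k^2\eta^{AB}}{kp^0}f\,dp-m(g^{\mu\nu}+2g^{0\mu}g^{0\nu}).
\end{equation}

Introduce the unknowns
\[
w^\nu=\fc^2a\,u^{0\nu},\qquad V^{ij}=-\fc^2(g^{00}g^{ij}+\delta^{ij}).
\]
Near $u=0$, the tensor $u$ is a smooth function of $\e^2(w/a,V)$ that vanishes at the origin. We have
\[
a\mathcal W(w/a)=g^{\alpha\beta}\partial_\alpha\partial_\beta w-\e^2(\cH'+\cH^2)g^{00}w .
\]
For $\mu=0$, the bracket in \eqref{red} equals $g^{00}u^{0\nu}$. In $\mathcal W(g^{00}g^{ij})$, the two terms containing $\cH'g^{00}g^{ij}u^{00}$ cancel. Consequently
\begin{align}
g^{\alpha\beta}\partial_\alpha\partial_\beta w^\nu&=2\Sigma^{0\nu}+mg^{00}u^{0\nu}+\fc^2a\cQ,\label{weq}\\
\mathcal WV^{ij}&=4\e^4\frac{\cH'}{a^2}g^{00}w^iw^j-\frac2a\big(g^{00}\Sigma^{ij}+g^{ij}\Sigma^{00}\big)+\fc^2\cQ .\label{Veq}
\end{align}

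At $t=0$ we choose
\begin{equation}\label{init}
N=1+\e^2\phi_\fc(0),\qquad b=0,\qquad\gamma=\gamma_0,\qquad \partial_0\gamma=2N\Pi_0-2\e\cH\gamma_0 .
\end{equation}
The derivatives $\partial_0N$ and $\partial_0g^{0i}$ are then fixed by \eqref{gauge}, since for $b=0$
\begin{equation}\label{Gam}
\Gamma^0=\frac1{N^2}\partial_0\log\frac{\sqrt{\det\gamma}}N,\qquad
\Gamma^i=-\partial_0g^{0i}-\frac{\partial_l(N\sqrt{\det\gamma}\,\gamma^{il})}{N\sqrt{\det\gamma}} .
\end{equation}

\subsection{Local existence}
Put $\mathfrak d=\|u\|_{L^\infty}+\|\partial_tu\|_{L^\infty}+\fc\|\nabla u\|_{L^\infty}$.

\begin{Lemma}\label{Lloc}
There is $\delta_0>0$, independent of $\fc$, with the following property. Suppose that at a time $t_0<T$ we are given $(u,\partial_tu)\in H^{s+1}\times H^s$ and $f\ge0$ with $\|f\|_s<\infty$ and $\mathfrak d\le\delta_0$. Then \eqref{Boltz}, \eqref{red} has a unique local solution in this class. Its norms are continuous in time, and its lifespan is bounded below in terms of $\fc$, $a(t_0)$, $T-t_0$ and the norms of the data. The solution issued from \eqref{constr}, \eqref{init} and \eqref{Gam} satisfies \eqref{gauge} and \eqref{EB}.
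\end{Lemma}
\begin{proof}
In this proof constants may depend on $\fc$ and on an upper bound for $a$, so $\hat p$ is bounded. By Lemma \ref{LQ}, $Q_k^\pm$ are bounded bilinear maps for the norms $\|\cdot\|_s$ and $\|\cdot\|_{s-3}$. The field $\cT-\partial_t$ is a sum of terms $r(t,x)\theta D$ with $r\in H^s$ and $\theta\in\mathcal S^0$. By \eqref{char},
\[
|\dot p\cdot\nabla_p\fe|\le C_*\mathfrak d\,\fc|p|\le C_*\mathfrak d(\fe+\fc k)
\]
with an absolute constant $C_*$. Since $\beta'=-\beta_0/(2T)$, the function $\cT\log\omega$ is bounded above as long as $\mathfrak d\le2\delta_0$, for a suitable $\delta_0$. Hence the usual $H^s$ energy estimate for $\cT$ holds in the norm $\|\cdot\|_s$.

We can now apply the standard iteration for quasilinear hyperbolic systems. Given $(u_l,f_l)$, solve the linear wave equations \eqref{red} with coefficients and sources computed from $(u_l,f_l)$, and solve
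\[
\cT_lf_{l+1}=N_la^{-3}\big[Q_k^+(f_l,f_l)-Q_k^-(f_{l+1},f_l)\big].
\]
This preserves $f\ge0$. On a short interval the iterates satisfy $\mathfrak d\le2\delta_0$, are bounded in $H^{s+1}\times H^s\times\|\cdot\|_s$, and contract in $H^{s-2}\times H^{s-3}\times\|\cdot\|_{s-3}$. Existence, uniqueness and continuity in time follow in the usual way.

Finally, \eqref{Boltz} implies $\operatorname{div}_{\mathbf g}\mathbf T=0$, because collisions conserve energy and momentum. By the Bianchi identity, $\Gamma^\mu-2\e\cH u^{0\mu}$ solves a linear homogeneous wave system. It vanishes at $t=0$, and so does its time derivative, by \eqref{constr}. Thus it vanishes identically. This is the classical propagation of the gauge, see \cite{CB}.
\end{proof}

\section{Global existence for the Einstein--Boltzmann system}

\subsection{A priori assumptions}
Let $\tilde w=(w^0-2\phi_\fc,w^1,w^2,w^3)$, and define
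\begin{gather*}
\cE[z]=\|\partial_tz\|_{H^s}+\fc\|\nabla z\|_{H^s},\\
\cM=\|(w,V)\|_{H^s}+\cE[V]+L^{-1}\cE[\tilde w]+\fc|\bar j| .
\end{gather*}
We assume that on an interval $[0,T')\subset[0,T)$
\begin{equation}\label{boot}
\|f\|_s\le K,\qquad\cM\le M,
\end{equation}
where the constants satisfy
\begin{equation}\label{small}
\cN\le K\le M,\qquad \e M\le\delta_1,\qquad\e M^2\le K .
\end{equation}
Here $\delta_1$ is a small constant that depends only on the quantities allowed in $\lesssim$. We shall meet \eqref{small} either by taking $K$ small or by taking $\fc$ large. Note that $m\lesssim K$, and that $\bar n$ is constant by \eqref{cont}.

First we check that
\begin{equation}\label{M0}
\cM(0)\lesssim\cN .
\end{equation}
Indeed, at $t=0$ the tensors $N^{-2}\gamma^{ij}$ and $N\sqrt{\det\gamma}\,\gamma^{ij}$ equal $\delta^{ij}+O(\e^3\cN)$ in $H^{s+1}$, and $\tilde w=O(\e\cN)$ in $H^{s+1}$. By \eqref{init}, \eqref{Gam} and \eqref{gauge}, $\partial_0u=O(\e^3\cN)$ in $H^s$. Finally, $\|\partial_t\phi_\fc\|_{H^s}\lesssim\cN$ by \eqref{cont}.

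Next we record some consequences of \eqref{boot}. The definitions, \eqref{cont} and the bound $L+\cH\lesssim a$ give, in this order,
\begin{gather}
\|u\|_{H^s}\lesssim\e^2\cM,\qquad \|\phi_\fc\|_{H^{s+2}}+\|\partial_t\phi_\fc\|_{H^{s+1}}\lesssim K,\label{c1}\\
\|\partial_tu\|_{H^s}\lesssim\e^2M,\qquad
\|\partial u\|_{H^s}\lesssim\e^2\Big(\frac Ka+\e M\Big),\qquad
\|\nabla b\|_{H^s}\lesssim\e^3M .\label{c2}
\end{gather}
In particular $\mathfrak d\lesssim\delta_1$, so Lemma \ref{Lloc} is available. Since $\fc^2a\nabla N=\frac12N^3\nabla w^0$, we can write $\fc^2aE\nabla N=\nabla\phi_\fc+Y_0$, where
\begin{equation}\label{c3}
\|Y_0-\tfrac12\nabla\tilde w^0\|_{H^s}\lesssim\e^2M^2L,\qquad\|Y_0\|_{H^s}\lesssim\e ML .
\end{equation}
Moreover,
\begin{equation}\label{c4}
\|(Y_1,\ Y_2,\ NE-I,\ N-1,\ \fc b-\fc\bar b)\|_{H^s}\lesssim\e^2M,\qquad|\fc\bar b|\lesssim\e M .
\end{equation}
Using $v=\fc\,\hat p/k$ in the small terms, we obtain the finite sum
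\begin{equation}\label{Tform}
\cT=\partial_t+a^{-1}\hat p\cdot\nabla-(\nabla\phi_\fc+Y_0)\cdot Z+\sum_lr_l(t,x)\theta_lD_l,
\end{equation}
with $\|r_l\|_{H^s}\lesssim\delta_1$, $\theta_l\in\mathcal S^1$, and each $D_l$ one of the fields $\partial_{x_i},Z_i$.

\subsection{Estimates on the distribution function}

\begin{Lemma}\label{LT}
Assume \eqref{boot} and \eqref{small}, and let $r\in\{s-3,s\}$. If $\cT h=S$, then
\begin{equation}\label{lin}
\frac d{dt}\|h\|_r^2\lesssim\big(L^2+\|f\|_{s-3}^2\big)\|h\|_r^2+\|f\|_s^2\|h\|_{s-3}^2+\|S\|_{r,*}^2 .
\end{equation}
In particular,
\begin{equation}\label{top}
\frac d{dt}\|f\|_s^2\lesssim\big(L^2+\|f\|_{s-3}^2\big)\|f\|_s^2 .
\end{equation}
\end{Lemma}
\begin{proof}
\emph{Step 1. The weight.} Let $\Theta=\|\nabla\phi_\fc+Y_0\|_{L^\infty}$. Then $\Theta\lesssim\|f\|_{s-3}+\delta_1L$, and hence $\Theta\lesssim\delta_1k$. By \eqref{wt} and \eqref{Tform}, there is $\kappa\gtrsim1$ such that
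\[
\cT\log\omega\le-\kappa\fe-\kappa|\hat p|^2+C\big(\Theta+\delta_1\jp{\hat p}\big)\Big(1+\frac{|p|}a\Big).
\]
If $0<R\le k/2$, then
\[
|p|/a\le2\fe/R+2R .
\]
This follows from \eqref{wt} when $|\hat p|\ge R$; otherwise $|p|\le2R$. We use this inequality with $R=4C\Theta/\kappa$, which is admissible for small $\delta_1$. We also use $\jp{\hat p}|p|/a\lesssim1+\fe$. For small $\delta_1$, the terms containing $\fe$ are then absorbed by $-\kappa\fe$.

By \eqref{alg}, the divergence in $(x,p)$ of the field $\cT-\partial_t$ is $O(\Theta+\jp{\hat p})$. Therefore
\[
2\cT\log\omega+\operatorname{div}(\cT-\partial_t)\le-\kappa\jp{\hat p}^2+C(1+\Theta^2).
\]
Multiply the equation for $D^\alpha h$ by $\omega^2D^\alpha h$ and integrate. Young's inequality gives
\begin{equation}\label{en0}
\frac d{dt}\|D^\alpha h\|_0^2\lesssim(1+\Theta^2)\|D^\alpha h\|_0^2+\|D^\alpha S\|_{0,*}^2+\|[\cT,D^\alpha]h\|_{0,*}^2 .
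\end{equation}

\emph{Step 2. Commutators.} By \eqref{alg}, the terms $\partial_t$ and $a^{-1}\hat p\cdot\nabla$ contribute at most $C\|h\|_r$ to $\|[\cT,D^\alpha]h\|_{0,*}$. Each remaining term in \eqref{Tform} has the form $\psi(t,x)\theta D$ with $\theta\in\mathcal S^1$. Its commutator with $D^\alpha$, applied to $h$, is a sum of terms
\[
\theta'\,\nabla^{\alpha_1}\psi\,D^{\alpha_2}h,\qquad\theta'\in\mathcal S^1,\quad
|\alpha_1|,|\alpha_2|\le r,\quad|\alpha_1|+|\alpha_2|\le r+1 .
\]
If $|\alpha_1|\le s-4$, we place $\nabla^{\alpha_1}\psi$ in $L^\infty_x$. Otherwise $|\alpha_2|\le4$, and we place $D^{\alpha_2}h$ in $L^\infty_x$. The resulting bound is
\[
C\|\psi\|_{H^{s-2}}\|h\|_r+C\|\psi\|_{H^s}\|h\|_{s-3}.
\]
Now $\|\nabla\phi_\fc\|_{H^{s-2}}\lesssim\|f\|_{s-3}$ and $\|\nabla\phi_\fc\|_{H^s}\lesssim\|f\|_s$, while $Y_0$ and $r_l$ are $O(L)$ in $H^s$. Inserting these bounds in \eqref{en0} proves \eqref{lin}. Taking $h=f$ and using Lemma \ref{LQ} proves \eqref{top}.
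\end{proof}

\subsection{Estimates on the metric}
Consider the wave operator
\[
\cP=-\fc^2N^2g^{\alpha\beta}\partial_\alpha\partial_\beta
=\partial_t^2-2\fc\,b\cdot\nabla\partial_t-\fc^2N^2g^{ij}\partial_i\partial_j .
\]

\begin{Lemma}\label{LW}
Assume \eqref{boot} and \eqref{small}. Let $\cP z+\mu(t)\partial_tz=G+\fc A$, where $\mu\ge0$ and $\bar A=0$. Then
\[
\cE[z](t)\lesssim\cE[z](0)+\sup_{[0,t]}\|A\|_{H^{s-1}}+\int_0^t\big(\|G\|_{H^s}+\|\partial_tA\|_{H^{s-1}}\big)dt' .
\]
\end{Lemma}
\begin{proof}
Let
\[
I=\sum_{|\alpha|\le s}\int\Big(|\nabla^\alpha\partial_tz|^2+\fc^2N^2g^{ij}\partial_i\nabla^\alpha z\,\partial_j\nabla^\alpha z\Big)dx\simeq\cE[z]^2 .
\]
By \eqref{c2}, $\|\partial_tu\|_{H^s}+\fc\|\nabla u\|_{H^s}\lesssim1$. Each commutator, and each term produced by integration by parts, contains $\partial_tu$ or a derivative of $\fc u$ in $x$, and is thus $O(I)$. The damping term has a favorable sign. Hence
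\[
\frac d{dt}\big(I-2\fc(A,z)_{H^s}\big)\le CI+C\|G\|_{H^s}\sqrt I-2\fc(\partial_tA,z)_{H^s}.
\]
Because $A$ has mean zero, $\fc|(A,z)_{H^s}|\lesssim\|A\|_{H^{s-1}}\sqrt I$, and the same holds for $\partial_tA$. Gr\"onwall's inequality concludes the proof, as $T$ is finite.
\end{proof}

\begin{Proposition}\label{PM}
Under \eqref{boot} and \eqref{small}, we have $\cM\le Ke^{C_1(1+K)}$ on $[0,T')$, where $1\le C_1\lesssim1$.
\end{Proposition}
\begin{proof}
\emph{Step 1. Time derivatives of the moments.} By \eqref{Boltz}, \eqref{Tform} and Lemma \ref{LQ},
\begin{equation}\label{ft}
\|\jp{\hat p}^{-1}\omega\,\partial_tf\|_{H^{s-1}_xL^2_p}\lesssim K(1+K)L .
\end{equation}
Also $|\partial_tv|\le\cH|v|\lesssim|p|$ and $\|\fc\partial_tb\|_{H^s}\lesssim1$. Thus $\partial_tj$ and $\partial_tJ$ obey the bound \eqref{ft} in $H^{s-1}$. By \eqref{cont},
\begin{equation}\label{phitt}
\|\partial_t^2\phi_\fc\|_{H^s}+\|\partial_t(j/a)\|_{H^{s-1}}\lesssim K(1+K)L .
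\end{equation}

\emph{Step 2. The total momentum.} Multiply \eqref{Boltz} by $p$ and integrate over $x$ and $p$. The collision term, $v\cdot\nabla f$ and $\fc\bar b\cdot\nabla f$ contribute nothing. By \eqref{c4}, the terms containing $Y_1$, $Y_2$, $NE-I$ or $b-\bar b$ contribute $O(\e^2MK)$. Integration by parts gives
\[
\int p_iZ_lf\,dp=-\delta_{il}n+O\big(\e^2K(1+M)\big)\quad\text{in }H^s .
\]
The leading term therefore equals $-\int n\nabla\phi_\fc\,dx$, which vanishes because $n=\bar n+\Delta\phi_\fc$. By \eqref{c3} and \eqref{small}, $\fc\|Y_0\|_{H^s}\lesssim L(\cM+K)$. We conclude that
\begin{equation}\label{mom}
\fc\Big|\frac{d\bar j}{dt}\Big|\lesssim KL(1+K+\cM).
\end{equation}

\emph{Step 3. The sources.} Since $0\le p^0/k-1\le\e^2|p|^2$, formula \eqref{Sigma} gives
\[
\Sigma^{00}=n-m,\qquad\Sigma^{0i}=\frac{2j_i}{\fc a},\qquad\Sigma^{ij}=(n-m)\delta^{ij},
\]
each up to an error $O(\e^2K(1+\cM))$ in $H^s$. By \eqref{c2} and \eqref{small},
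\[
\fc^4a\|\cQ\|_{H^s}\lesssim K^2/a+\e^2M^2a,\qquad \fc^4\|\cQ\|_{H^s}\lesssim K(1+K).
\]
By \eqref{c1} and \eqref{phitt},
\[
\|\cP\phi_\fc+\fc^2(n-\bar n)\|_{H^s}\lesssim K(1+K)L+K\cM .
\]
Multiply \eqref{weq} by $-\fc^2N^2$. The term $-2\fc^2(n-m)$ cancels against $2\cP\phi_\fc$, up to $2\fc^2|\bar n-m|\le2K$. Hence
\begin{equation}\label{wfin}
\begin{gathered}
\cP\tilde w^0=G^0,\qquad\cP w^i=-\frac{4\fc}a(j_i-\bar j_i)+G^i,\\
\|G^\nu\|_{H^s}\lesssim(1+K)(KL+\cM)+\e^2M^2a .
\end{gathered}
\end{equation}
Next we have
\[
-\fc^2N^2\mathcal W=\cP+2\cH\partial_t-2\fc\cH\,b\cdot\nabla .
\]
The term $\fc\cH b\cdot\nabla V$ is $O(\e^2M^2)$ in $H^s$, and so is $\fc^2$ times the first term on the right of \eqref{Veq}. In $g^{00}\Sigma^{ij}+g^{ij}\Sigma^{00}$, the leading terms cancel. Therefore
\begin{equation}\label{Vfin}
\|(\cP+2\cH\partial_t)V\|_{H^s}\lesssim(1+K)(K+\cM).
\end{equation}

\emph{Step 4. Conclusion.} Apply Lemma \ref{LW} to \eqref{wfin} and \eqref{Vfin}, using \eqref{M0} and \eqref{phitt}. By \eqref{int} and \eqref{small}, the last term in the bound for $G^\nu$ has time integral $O(KL)$. This is the reason for the factor $L^{-1}$ in $\cM$. We bound $\|(w,V)\|_{H^s}$ and $\fc|\bar j|$ by integrating their time derivatives, using \eqref{c1} and \eqref{mom}. Altogether,
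\[
\cM(t)\lesssim(1+K)\Big(K+\int_0^tL\cM\,dt'\Big).
\]
The claim follows from Gr\"onwall's inequality and \eqref{int}.
\end{proof}

\subsection{Proof of Theorem \ref{T1}}\label{S34}
For small $\delta$ we have $m\lesssim\cN\le1$. The bounds for $T$ and $\cH/a$ then depend only on $H$. We may assume $\cN>0$, since otherwise $g=\eta$ and $f=0$.

If $K\le1$, then \eqref{top} and \eqref{int} give $\|f\|_s\le C_2\cN$ with $1\le C_2\lesssim1$. Choose $K=2C_2\cN$ and $M=2Ke^{2C_1}$. For small $\delta$, we have $K\le1$ and \eqref{small} holds for every $\fc\ge1$. By Proposition \ref{PM}, both inequalities in \eqref{boot} improve by a factor of two. They hold at $t=0$, by \eqref{M0} after enlarging $C_1$. Lemma \ref{Lloc} and a continuity argument now extend the solution to $[0,T)$. The estimate \eqref{bound} follows from \eqref{c1} and \eqref{c2}.

By \eqref{c2} and \eqref{ft}, $\partial_tu$ and $\partial_tf$ are integrable on $[0,t_\infty)$, with values in $H^s$ and $L^2$ respectively. Thus $u$ and $f$ have limits, and $u^{0\nu}=\e^2w^\nu/a\to0$.

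Finally, consider a future inextendible causal geodesic, with constants now allowed to depend on $\fc$. As $g$ is uniformly close to $\eta$, the time $t$ tends to $t_\infty$ along it. The geodesic obeys \eqref{char}, with $p^0=|p|$ in the null case. Since $|\nabla N|\lesssim L/a$, we obtain $|\dot p|\lesssim L+|p|$. Thus $p$ is bounded and $p^0\lesssim a$. The affine parameter $\tau$ satisfies
\[
\frac{d\tau}{dt}=\frac{\fc a^2N}{p^0}\gtrsim a .
\]
Since $\int_0^{t_\infty}a\,dt=\infty$, the geodesic is future complete. \qed

\section{Global-in-time Newtonian limit}

From now on, constants may depend on $F$. Since $\omega\le\jp p^6e^{\beta_0|p|^2/2}$, we have $\|F\|_s\lesssim1$. The same bound holds with any additional polynomial weight.

\subsection{Construction of the initial data}
We prove part (1) of Theorem \ref{T2} by the conformal method \cite{CB}. Let $F_0=F(0)$ and $j_0=\int pF_0\,dp$. Since $\bar j_0=0$, Fourier series give a symmetric trace-free tensor $A\in H^{s+1}$ with $\partial_lA_{il}=-2j_{0,i}$. We look for
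\[
\gamma_0=\psi^4I,\qquad\Pi_0=\e\lambda\gamma_0+\e^3\psi^{-2}A,\qquad f_0=\psi^{-8}F_0,
\]
where $\lambda>0$ is a constant and $\psi=1-\e^2y/2$ with $\bar y=0$. The second equation in \eqref{constr} then holds for all $y$ and $\lambda$. The first one becomes
\[
4\Delta y+6(\lambda^2-H^2)\psi^5=4\psi^{-3}\int\e p^0F_0\,dp+\e^4\psi^{-7}|A|^2 .
\]
This can be written as
\[
4\Delta y+6\lambda^2=6H^2+4\int F_0\,dp+\e^2\mathcal R_\e(y,\lambda^2).
\]
The map $\mathcal R_\e:H^{s+2}\times\R\to H^s$ is bounded and Lipschitz on bounded sets, uniformly for small $\e$. The left side is an isomorphism from the pairs $(y,\lambda^2)$ with $\bar y=0$ onto $H^s$. By the contraction principle, there is a solution with
\[
\|y-\phi(0)\|_{H^{s+2}}\lesssim\e^2,\qquad\lambda^2=H^2+\tfrac23m+O(\e^2)=\cH(0)^2+O(\e^2).
\]
Here $\phi$ is normalized to have mean zero. Since $n(0)=\psi^{-2}\int F_0\,dp$ and $j(0)=\psi^{-8}j_0$, the bound \eqref{prep} follows.

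\subsection{The convergence estimate}

\begin{Proposition}\label{PC}
Assume \eqref{prep}, \eqref{boot} and \eqref{small}. Let $X'=-\fc\bar b$ and $X(0)=0$. Then, on $[0,T')$,
\[
\|f(t,\cdot+X(t),\cdot)-F(t)\|_{s-3}\le C_M\e^2,
\]
where $C_M$ depends on $M$, on $F$ and on the bound \eqref{prep}, but not on $\fc$ or $T'$.
\end{Proposition}
\begin{proof}
Constants in this proof may depend on $M$. We replace $F$ and $\phi$ by their values at $x-X(t)$. This adds the term $\fc\bar b\cdot\nabla F$ to $\partial_tF$.

\emph{Step 1. The consistency error.} By \eqref{VPB} and the definition of $\cT$,
\begin{equation}\label{TF}
\cT F=a^{-3}Q(F,F)-\nabla(\phi_\fc-\phi)\cdot ZF-Y_0\cdot ZF+R_1,
\end{equation}
where
\begin{align*}
R_1={}&\big(NEv-a^{-1}p-\fc b+\fc\bar b\big)\cdot\nabla F+\nabla\phi\cdot(\nabla_p-Z)F\\
&+\big(Y_1\hat p+Y_2(v,\hat p)\big)\cdot ZF .
\end{align*}
The functions $\hat p-p$ and $p^0/k-1$, and their derivatives, are bounded by $\e^2$ times a polynomial in $|p|$. Thus \eqref{c4} gives $\|R_1\|_{s-3}\lesssim\e^2$. The term $Y_0\cdot ZF$ is only $O(\e L)$, and we remove it next.

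\emph{Step 2. The corrector.} Define
\[
\chi=\tfrac12\e^2\nabla\Delta^{-1}\partial_t\tilde w^0\quad\text{if }a(t)\le\fc^2,\qquad
\chi=0\quad\text{if }a(t)>\fc^2,
\]
where $\Delta^{-1}$ annihilates constants. In the first range $L\le2$. Hence $\|\chi\|_{H^s}\lesssim\e^2$, and $\|G^0\|_{H^s}\lesssim1$ by \eqref{wfin}. The equation for $\tilde w^0$ reads
\[
\Delta\tilde w^0-\e^2\partial_t^2\tilde w^0
=-2\e\,b\cdot\nabla\partial_t\tilde w^0-(N^2g^{ij}-\delta^{ij})\partial_i\partial_j\tilde w^0-\e^2G^0 .
\]
Its right side is $O(\e^2)$ in $H^{s-1}$. Applying $\frac12\nabla\Delta^{-1}$ and using \eqref{c3}, we find $\|Y_0-\partial_t\chi\|_{H^s}\lesssim\e^2$ in the first range. In the second range, \eqref{c3} gives
\[
\int\|Y_0\|_{H^s}^2\,dt\lesssim\e^2\int_{\fc^2}^\infty(1+\e\log a)^2\frac{da}{a^2}\lesssim\e^4 .
\]
So, with $\partial_t\chi$ computed separately in the two ranges,
\begin{equation}\label{corr}
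\int_0^{T'}\|Y_0-\partial_t\chi\|_{H^s}^2\,dt\lesssim\e^4 .
\end{equation}
By \eqref{VPB}, $|\partial_tF|_{s-1,3\beta_0/4}\lesssim1$. Therefore
\[
\cT(\chi\cdot ZF)=\partial_t\chi\cdot ZF+R_2,\qquad\|R_2\|_{s-3}\lesssim\e^2 .
\]

\emph{Step 3. The difference.} Put $h=f-F-\chi\cdot ZF$. By \eqref{Boltz} and \eqref{TF},
\begin{align*}
\cT h={}&Na^{-3}\big[Q_k(f-F,f)+Q_k(F,f-F)\big]+a^{-3}(NQ_k-Q)(F,F)\\
&+\nabla(\phi_\fc-\phi)\cdot ZF+(Y_0-\partial_t\chi)\cdot ZF-R_1-R_2 .
\end{align*}
We have
\[
\|f-F\|_{s-3}+\|\nabla(\phi_\fc-\phi)\|_{H^{s-2}}\lesssim\|h\|_{s-3}+\e^2 .
\]
Lemmas \ref{LQ} and \ref{LD}, together with \eqref{c4}, now give
\[
\|\cT h\|_{s-3,*}\lesssim\|h\|_{s-3}+\e^2+\|Y_0-\partial_t\chi\|_{H^s}.
\]
Apply Lemma \ref{LT} with $r=s-3$, and then Gr\"onwall's inequality with \eqref{int} and \eqref{corr}. The initial value of $h$ is $O(\e^2)$, and so is its possible jump at $a=\fc^2$. We obtain $\|h\|_{s-3}\lesssim\e^2$, which proves the proposition.
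\end{proof}

\subsection{Proof of Theorem \ref{T2}}
It remains to prove part (2). Let
\[
K_0=1+\sup_{\fc,\,t}\|F(t)\|_{s-3}.
\]
As long as \eqref{boot}, \eqref{small} and $\|f\|_{s-3}\le K_0$ hold, \eqref{top} gives $\|f\|_s\le K_1$. The constant $K_1$ depends only on $F$ and on the bound \eqref{prep}; in particular it does not depend on $K$, $M$ or $\fc$. We may assume $K_1\ge\sup_\fc\cN$.

Choose $K=2K_1$ and $M=2Ke^{C_1(1+K)}$. Then choose $\fc_0$ so large that \eqref{small} holds and $C_M\e^2\le1$ for $\fc\ge\fc_0$. On any interval where \eqref{boot} holds, Proposition \ref{PC} gives $\|f\|_{s-3}\le K_0$, and hence $\|f\|_s\le K/2$. Proposition \ref{PM} gives $\cM\le M/2$. By Lemma \ref{Lloc} and continuity, the solution exists on $[0,T)$ and satisfies \eqref{boot} there. Since $\cN\gtrsim m>0$, this implies \eqref{bound}.

Proposition \ref{PC} now gives the first bound in \eqref{rate}, and $|X|\lesssim\e$ by \eqref{c4}. Since $\partial_{p_i}=(k/p^0)Z_i$ with $k/p^0\in\mathcal S^0$, the second bound follows from the Sobolev embedding in six dimensions.

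The bounds on $\cE[\tilde w]$ and $\cE[V]$ give
\[
\nabla u^{\mu\nu}=2\e^2a^{-1}\delta^{\mu\nu}\nabla\phi_\fc+O(\e^3)\quad\text{in }H^s .
\]
After the translation, $\nabla(\phi_\fc-\phi)=O(\e^2)$ in $H^{s-2}$. Inverting $g^{\mu\nu}$ proves \eqref{rateg}. If $T=t_\infty$, the last two paragraphs of Section \ref{S34} apply without change. \qed

\section{Regular solutions of the Newtonian system}

\begin{proof}[Proof of Proposition \ref{P3}]
Write $|\cdot|_r=|\cdot|_{r,\beta(1-t/(2T))}$, and let $|\cdot|_{r,*}$ be the same norm with the weight divided by $\jp p$. The proof of Lemma \ref{LQ} applies to $Q$ in these norms, since $|p|^2$ is a collision invariant and $Q$ commutes with translations. The proof of Lemma \ref{LT} applies as well, and the decrease of the weight now yields the gain $\beta|p|^2/T$. Thus a solution of
\[
\partial_th+a^{-1}p\cdot\nabla h-\nabla\phi\cdot\nabla_ph=S,
\]
with $\phi$ the potential of $F$, satisfies for $r\in\{s-3,s\}$
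\begin{equation}\label{newt}
\frac d{dt}|h|_r^2\le C\Big(1+\frac1T\Big)|h|_r^2
+CT\big(|F|_{s-3}^2|h|_r^2+|F|_s^2|h|_{s-3}^2+|S|_{r,*}^2\big).
\end{equation}
Here $C=C(s,\beta)$. In particular, a solution of \eqref{VPB} satisfies
\begin{equation}\label{newt2}
\frac d{dt}|F|_s^2\le C\Big(1+\frac1T+T|F|_{s-3}^2\Big)|F|_s^2 .
\end{equation}
By \eqref{newt}, the iteration of Lemma \ref{Lloc} gives a local solution, which continues as long as $|F|_s$ stays bounded. By \eqref{newt2}, this is the case on all of $[0,T)$ if $T|F_0|_{s,\beta}\le C^{-1}e^{-CT}$, for a larger $C$. This gives local existence. Since $t_\infty\le1/H$, it also gives (a).

For (b), let $F^*$ be the solution with datum $F_0^*$. In the time variable $\int_0^ta^{-3}dt'$, it solves the spatially homogeneous Boltzmann equation for hard spheres. By the Sobolev embedding, $F_0^*$ is bounded by a Maxwellian. Gamba, Panferov and Villani \cite{GPV} proved that the solution is then bounded by some Maxwellian for all times. After decreasing $\beta$, the norm $|F^*|_0$ is therefore bounded on $[0,t_\infty)$. For functions independent of $x$, the Leibniz rule and the analogue of \eqref{L2} give
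\[
|Q(F^*,F^*)|_{r,*}\lesssim|F^*|_{r-1}|F^*|_r\qquad(r\ge1).
\]
By induction on $r$ and Gr\"onwall's inequality, $|F^*|_s$ is bounded on $[0,t_\infty)$.

The difference $h=F-F^*$ solves the linear equation above with
\[
S=a^{-3}\big[Q(h,F)+Q(F^*,h)\big]+\nabla\phi\cdot\nabla_pF^*,\qquad\Delta\phi=\int h\,dp .
\]
As long as $|F|_s\le K$, \eqref{newt} gives $|h|_{s-3}\le C_K|F_0-F_0^*|_{s,\beta}$. If the right side is at most one, then \eqref{newt2} bounds $|F|_s$ by a constant independent of $K$. Choose $K$ to be twice this constant, and then choose $\delta$ small. A continuity argument completes the proof.
\end{proof}

\end{document}
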